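\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prp}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\ga}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\begin{document}
\noindent\parbox{4.5in}{\small Number Theory / Algebraic Geometry\\
Th\'eorie des Nombres / G\'eom\'etrie Alg\'ebrique}

\begin{center}\large\bf Lang's conjecture and moments of torsion in class groups
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small
{\bf Abstract.} Assume that rational points are never Zariski dense on a
variety of general type. We prove that, for all $n$ and $\ell$, the sizes of
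the $\ell$-torsion subgroups of the class groups of the number fields of degree
$n$ and discriminant at most $X$ have sum $O(X^{1+\eps})$. For quadratic fields
the second moment satisfies the same bound. Up to the factor $X^\eps$, these
are the bounds predicted by Cohen, Lenstra and Martinet. The weak form of
Malle's conjecture for dihedral groups of order $2\ell$, with $\ell$ an odd
prime, follows.

\begin{center}\normalsize\bf La conjecture de Lang et les moments de la torsion
des groupes de classes\end{center}

{\bf R\'esum\'e.} Sous la conjecture de Lang, nous obtenons \`a un facteur
$X^\eps$ pr\`es la majoration attendue du premier moment de la $\ell$-torsion
des groupes de classes, en tout degr\'e et pour tout $\ell$, ainsi que celle du
second moment pour les corps quadratiques.}

\bigskip

By {\em Lang's conjecture} we mean the weak form of \cite[Conjecture 5.7]{lang}:
if $W$ is a positive dimensional variety of general type over a number field
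$k$, then $W(k)$ is not Zariski dense. This statement involves no heights and
no counting. Caporaso, Harris and Mazur \cite{chm} discovered that it
nevertheless bounds uniformly the number of rational points on curves of a
given genus $g\ge2$. We show here that it also controls class groups.

For a number field $K$ of discriminant $D_K$, put $h_\ell(K)=\#\Cl(K)[\ell]$.
In fixed degree the trivial bound is $h_\ell(K)\ll|D_K|^{1/2+\eps}$, and one
conjectures $h_\ell(K)\ll|D_K|^\eps$ (see \cite{bs,ptw}). Even the averaged form
of this conjecture is open. In accordance with the heuristics of Cohen--Lenstra
and Cohen--Martinet \cite{cl,cm}, one expects
\begin{equation}\label{moment}
\sum_{[K:\Q]=n,\ |D_K|\le X}h_\ell(K)^r\ll X^{1+\eps}.
\end{equation}
Apart from cases coming from genus theory, this is known for $r=1$ in a few
instances, notably $(n,\ell)=(2,3)$ \cite{dh} and $(3,2)$ \cite{bh}.

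We prove that Lang's conjecture implies (\ref{moment}) for $r=1$ and all $n$
and $\ell$, and for $r=n=2$ and all $\ell$. Fields are counted up to
isomorphism, and $d_K$ is the squarefree integer such that $D_K/d_K$ is a
square.

\begin{thm}\label{t1}
Assume Lang's conjecture. For all $n\ge2$, $\ell\ge1$ and $\eps>0$,
$$\sum_{[K:\Q]=n,\ |D_K|\le X}\frac{h_\ell(K)}{|D_Kd_K|^{1/2}}
\ll_{n,\ell,\eps}X^\eps .$$
In particular the sum of $h_\ell(K)$ over these fields is $O(X^{1+\eps})$, and
the sum over those of square discriminant is $O(X^{1/2+\eps})$.
\end{thm}

\begin{thm}\label{t2}
Assume Lang's conjecture. Let $\ell\ge3$ be odd, let $r\ge1$ be an integer, and
put $\theta=\lfloor r(\frac12-\frac1\ell)\rfloor$. Then
$$\sum_{[K:\Q]=2,\ |D_K|\le X}h_\ell(K)^r\ll_{\ell,r,\eps}X^{1+\theta+\eps}.$$
In particular {\rm(\ref{moment})} holds for $n=2$ when $r\le2$, when $\ell=5$
and $r\le3$, and when $\ell=3$ and $r\le5$.
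\end{thm}

\begin{cor}\label{c1}
Assume Lang's conjecture.
\begin{enumerate}
\item[\rm(i)] Let $0<\eta<1$. All but $O(X^{1-\eta+\eps})$ fields of degree $n$
with $|D_K|\le X$ satisfy $h_\ell(K)\le|D_K|^\eta$.
\item[\rm(ii)] For odd $\ell\ge3$, every quadratic field satisfies
$h_\ell(K)\ll|D_K|^{1/2-1/\ell+\eps}$. Thus $h_3(K)\ll|D_K|^{1/6+\eps}$.
\item[\rm(iii)] Let $\ell$ be an odd prime. There are $X^{2/(\ell-1)+o(1)}$
fields of degree $\ell$, and $X^{1/\ell+o(1)}$ fields of degree $2\ell$, with
$|D_K|\le X$ and Galois closure dihedral of order $2\ell$. These are the
exponents conjectured by Malle \cite{malle}.
\end{enumerate}
\end{cor}

\head{Remarks.} By genus theory, the $2$-part of $\ell$ changes $h_\ell(K)$ by a
factor $O(|D_K|^\eps)$ when $K$ is quadratic, so nothing is lost by taking
$\ell$ odd in Theorem \ref{t2}. The exponent $1$ in Theorem \ref{t1} is optimal
whenever there are $\gg X$ fields of degree $n$, for example for $n\le5$. The
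exponent $1/2$ is optimal for cyclic cubic fields.

Earlier bounds valid for general $\ell$ save an exponent $O(1/\ell)$ over the
trivial bound; see \cite{sound,hbp,epw,fw,kt}. For instance, for imaginary
quadratic fields and primes $\ell\ge5$, Heath-Brown and Pierce \cite{hbp} obtain
the exponents $\frac32-\frac3{2\ell+2}$ and $2-\frac3{\ell+2}$ for the first two
moments. As far as we know, the exponent $1$ for general $\ell$ has not been
deduced from the generalized Riemann hypothesis (GRH). For an individual
quadratic field, GRH gives the exponent $\frac12-\frac1{2\ell}$ \cite{ev}, and
for $\ell=3$ an exponent slightly below $0.32$ is known unconditionally
\cite{ck}. For $\ell=3$ and $5$, GRH together with the Birch--Swinnerton-Dyer
conjecture gives $\frac14$ \cite{wong,st}; this is weaker than (ii) for
$\ell=3$ and stronger for $\ell=5$. All our results are conditional, and we do
not obtain the pointwise bound $|D_K|^\eps$; see the last remark of this note.

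The following ingredients are not new. Proposition \ref{p1} is a variant of the
uniformity theorems of Abramovich and Voloch \cite{av}. Its proof is an
ultrapower form of the argument with prolongable tuples of Abramovich
\cite{ab1} and Pacelli \cite{pac}. A statement of this kind appears in
\cite{egt}, where it is used to count points after slicing by general linear
forms until the fibres are of general type. The relation between counting
number fields and counting points on quotient varieties is studied in
\cite{yas}, and we claim no novelty for the case $\ell=1$ of Theorem \ref{t1}.
The equation $y^2-Dz^2=4x^\ell$ is the classical one for torsion in quadratic
class groups; see \cite{sound,hbp}.

\head{Preliminaries on fibres of general type.} A variety is of general type if
a smooth projective model of it is. This property passes to generically finite
covers. By the easy addition inequality for Kodaira dimension, it also passes
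from the total space of a fibration to the geometric generic fibre.

We use Abramovich's fibered power theorem \cite[Theorem 0.1]{ab2}: {\em if
${\cal Y}\to T$ is a smooth projective family of positive dimensional varieties
of general type over an irreducible base, then some fibre power ${\cal Y}^j_T$
has a dominant rational map to a positive dimensional variety of general type.}
If the family is defined over $\Q$, the map and its target can be taken over a
number field, by spreading out and specializing.

\begin{prp}\label{p1}
Assume Lang's conjecture. Let $Z$ be a geometrically integral affine variety
over $\Q$, and let $\varphi:Z\to\A^k$ be a dominant morphism over $\Q$. Suppose
that the components of the geometric generic fibre are of general type. Then
there are a nonzero $G\in\Q[Z]$ and an integer $M$ such that each fibre of
$\varphi$ contains at most $M$ rational points with $G\ne0$.
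\end{prp}

\noindent{\bf Proof:} Suppose not, and list the nonzero elements
$G_1,G_2,\dots$ of $\Q[Z]$. For each $j$ there are $t_j\in\Q^k$ and a set $S_j$
of $j$ rational points of $\varphi^{-1}(t_j)$ at which $G_1\cdots G_j\ne0$. Let
${}^*\Q$ be a nonprincipal ultrapower of $\Q$ indexed by $j$. The $t_j$ define
$t\in{}^*\Q^k$, and the $S_j$ define an infinite internal set
$S\subset Z({}^*\Q)$ lying over $t$. Every point of $S$ is a generic point of
$Z$ over $\Q$.

Let $Y$ be a positive dimensional component of the Zariski closure of $S$ over
${}^*\Q$. Since $S\cap Y$ is dense in $Y$, the variety $Y$ is geometrically
integral. Choose a finitely generated field $F$, with
$\Q(t)\subset F\subset{}^*\Q$, over which $Y$ is defined. By density and
$\aleph_1$-saturation we can choose successively $P_1,P_2,\ldots\in S\cap Y$,
with $P_j$ generic on $Y$ over the countable field $F(P_1,\dots,P_{j-1})$.
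Therefore each function field $F(Y^j)$ embeds in ${}^*\Q$.

We claim that $Y$ is of general type (compare \cite[Lemma 3.3]{stable}). Work in
an algebraic closure of ${}^*\Q$, and let $F_0$ be the algebraic closure of
$\Q(t)$. By hypothesis $F_0(P_1)/F_0$ is of general type. Let $\tau$ be a
maximal subset of $F$ that is algebraically independent over $F_0(P_1)$, and
let $F_1$ be the algebraic closure of $F_0(\tau)$. Then $F_1(P_1)/F_1$ is of
general type. By maximality, $F_1F(P_1)$ is finite over $F_1(P_1)$, so it too is
of general type over $F_1$. Since $F_1F$ is algebraic over $F$, the field
$F_1F(P_1)$ is the function field of $Y$ over $F_1F$. Easy addition proves the
claim.

Spread out a smooth projective model of $Y$ to a smooth family ${\cal Y}\to T$
of varieties of general type, with $\Q(T)=F$. The base is geometrically
integral, because $\Q$ is algebraically closed in ${}^*\Q$. Each
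${\cal Y}^j_T$ has a ${}^*\Q$-point that is generic over $\Q$, so by \L o\'s's
theorem its rational points are dense. The fibered power theorem now
contradicts Lang's conjecture. \hfill$\Box$

\head{Terminology:} Let $\cal K$ be a function field of dimension $d$ over $\C$.
By a {\em valuation} we mean $v=\ord_E$, for a prime divisor $E$ on a smooth
projective model. For a nonzero rational $d$-form $\omega$ put
$A_\omega(v)=1+\ord_E\omega\in\Z$. We use three standard facts.
\begin{enumerate}
\item[(a)] If ${\cal K}'/{\cal K}$ is finite, some valuation $v'$ of
${\cal K}'$ restricts to a positive multiple $cv$ of $v$, and then
$A_\omega(v')=cA_\omega(v)$. This is the Hurwitz formula.
\item[(b)] If $\omega=f_0\,df_1\wedge\dots\wedge df_d$, then
$A_\omega(v)\ge v(f_0)+\dots+v(f_d)$, since a product of logarithmic
differentials has at most simple poles.
\item[(c)] If $v$ has a centre on a smooth model, and $\omega$ is regular at the
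generic point of that centre, then $A_\omega(v)\ge1$.
\end{enumerate}

A {\em weighted variety} is a geometrically integral closed subvariety
$V\subset\A^N_\Q$ of dimension $d\ge1$, together with positive integer weights
$w_i$ for the coordinates $\xi_i$. For $B\ge1$ and a valuation $v$ of $\C(V)$,
put
$$V[B]=\{P\in V\cap\Z^N:\ |\xi_i(P)|\le B^{w_i}\mbox{ for all }i\},$$
$$\mu(v)=\max\{0,\,-v(\xi_1)/w_1,\,\dots,\,-v(\xi_N)/w_N\}.$$
Let $a>0$. We say that $V$ {\em has exponent at most $a$} if there is a nonzero
rational $d$-form $\omega$ on $V_\C$ such that, for every $v$,
\begin{equation}\label{exp}
A_\omega(v)\ge-a\mu(v),\qquad\mbox{and}\qquad A_\omega(v)>0\ \mbox{ if }\mu(v)=0.
\end{equation}
By (a), it is enough to check (\ref{exp}) on a finite extension of $\C(V)$.

The next proposition is unconditional. Passing to a high power of $V$ makes the
term $2b$ in it negligible.

\begin{prp}\label{p2}
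Let $V$ have exponent at most $a$. Let $b>2a$ be a common multiple of the
weights, and let $m\ge5$. There are an integer $k$ with $bk\le ma+2b$, and
polynomials $F_1,\dots,F_k$ on $(\A^N)^m$ with integer coefficients and weighted
degree at most $b$, such that $\varphi=(F_1,\dots,F_k):V^m\to\A^k$ is dominant
and the components of its geometric generic fibre are of general type.
\end{prp}

\noindent{\bf Proof:} Let $\cal R$ be the space of functions on $V_\C$ spanned by
the monomials of weight at most $b$. It contains $1$, the $\xi_i$ and the
$\xi_i^{b/w_i}$, so $-\min v({\cal R})=b\mu(v)$. Choose a smooth projective
model $\overline V$ on which $\cal R$ defines a morphism. Then $\cal R$
generates ${\cal O}(H_0)$, where $H_0=\sum_Eb\mu(\ord_E)E$. We may assume that
the supports of $H_0$ and ${\rm div}\,\omega$ lie in a simple normal crossings
divisor.

Put ${\cal R}_m=\sum_j\pr_j^*{\cal R}$ and $\Omega=\bigwedge_j\pr_j^*\omega$.
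Choose a smooth projective model $\overline Z$ of $V^m$ on which ${\cal R}_m$
defines a morphism. Then ${\cal R}_m$ generates ${\cal O}(H)$ for an effective
divisor $H$, and
$$v(H)=-\min v({\cal R}_m)=\max_jv(\pr_j^*H_0)$$
for every valuation $v$ of $\C(V^m)$. The morphism is birational onto its image,
so $H$ is nef and big. We claim that on $\overline Z$
\begin{equation}\label{eff}
{\rm div}\,\Omega+(ma/b+1)H\ge0.
\end{equation}

Let $v$ correspond to a prime divisor of $\overline Z$. By the second half of
(\ref{exp}), $\omega$ is regular on $\overline V$ away from $H_0$. So if
$v(H)=0$, then $\Omega$ is regular at the centre of $v$ on $\overline V^m$, and
$v(\Omega)\ge0$ by (c).

Now suppose $v(H)\ge1$. Near a closed point of that centre, take coordinates
$t_i$ on $\overline V^m$ adapted to the normal crossings divisor. Up to units,
$\sum_j\pr_j^*H_0$ has an equation $\prod t_i^{n_i}$, and
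$\Omega=\prod t_i^{c_i}\bigwedge dt_i/t_i$. The first half of (\ref{exp}) gives
$c_i\ge-an_i/b$. Since $v(t_i)\ge0$, fact (b) yields
$$1+v(\Omega)\ge\sum c_iv(t_i)\ge-\frac ab\sum_jv(\pr_j^*H_0)\ge-\frac{ma}b\,v(H).$$
As $v(H)\ge1$, this proves (\ref{eff}).

Take $k=\lfloor ma/b\rfloor+2$. Then $k<m\le\dim\overline Z$, and
$K_{\overline Z}+kH$ is big by (\ref{eff}). By Bertini's theorem, the tuples in
a dense open subset ${\cal U}\subset{\cal R}_m^k$ cut out smooth subvarieties
$Y\subset\overline Z$ of codimension $k$, with no component inside any
prescribed proper closed subset. They are nonempty because $H$ is nef and big.
Writing $K_{\overline Z}+kH$ as the sum of an ample and an effective
$\Q$-divisor, we can therefore arrange that $K_Y=(K_{\overline Z}+kH)|_Y$ is big
on each component of $Y$, and that each component meets a fixed common open
subset of $V^m$ and $\overline Z\setminus H$.

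Choose $(F_1,\dots,F_k)\in{\cal U}$ with integer coefficients. Since
$1\in{\cal R}_m$, the tuple $(F_1-z_1,\dots,F_k-z_k)$ lies in $\cal U$ for
general $z\in\C^k$. Hence $\varphi$ is dominant, and the components of its
general fibre are of general type. Taking $z$ with algebraically independent
coordinates gives the assertion on the geometric generic fibre.
\hfill$\Box$

\medskip
Proposition \ref{p1} says nothing about the hypersurface $G=0$. We avoid it by
counting points that come in dominant polynomial families. A {\em box} is a
product of finite intervals of integers, called its sides.

\begin{prp}\label{p3}
Assume Lang's conjecture. Let $V$ be a weighted variety of dimension $d$ and
exponent at most $a$. Fix a nonzero $g\in\Q[V]$ and numbers $\delta,C,\eps>0$.
There are constants $L$ and $C'$ with the following property. Let $B\ge1$, let
$\psi_\alpha:\A^d_\C\to V_\C$ be finitely many dominant polynomial maps of degree
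at most $\delta$, and let $Q_\alpha\subset\Z^d$ be boxes whose sides have at
least $L$ elements. Suppose that $\psi_\alpha(Q_\alpha)\subset V[B]$, and that
each point with $g\ne0$ has at most $C$ preimages in the disjoint union of the
$Q_\alpha$. Then
$$\sum_\alpha\#Q_\alpha\le C'B^{a+\eps}.$$
\end{prp}

\noindent{\bf Proof:} Apply Proposition \ref{p2} with $m\ge2b/\eps$, and then
Proposition \ref{p1}, obtaining $G$ and $M$. Multiply $G$ by
$\prod_j\pr_j^*g$. Each $F_i$ takes $O(B^b)$ values on $V[B]^m$. So the number of
points of $V[B]^m$ with $G\ne0$ is $O(B^{bk})=O(B^{m(a+\eps)})$.

For any $\alpha_1,\dots,\alpha_m$, the polynomial
$G\circ(\psi_{\alpha_1}\times\dots\times\psi_{\alpha_m})$ is nonzero and has
degree at most $\delta\deg G$. Take an integer $L>2\delta\deg G$. By the
Schwartz--Zippel lemma, this polynomial is nonzero on at least half of
$Q_{\alpha_1}\times\dots\times Q_{\alpha_m}$. Summing over the tuples gives
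$\frac12(\sum\#Q_\alpha)^m\ll C^mB^{m(a+\eps)}$. \hfill$\Box$

\head{Proof of the theorems.} We attach a box to each torsion class, map these
boxes to two explicit weighted varieties, and bound the exponents of those
varieties.

\head{Notation:} $K$ is a field of degree $n$, with complex embeddings
$\sigma_1,\dots,\sigma_n$. For Theorem \ref{t1} put $e=2\ell$. For Theorem
\ref{t2}, where $\ell$ is odd, put $e=\ell$.

\begin{lem}\label{l1}
To each $c\in\Cl(K)[\ell]$ one can attach a linear automorphism
$\lambda_c=(\lambda_{c,1},\dots,\lambda_{c,n})$ of $\C^n$, and boxes
$Q_c(X)\subset\Z^n$ for $X\ge1$, with the following properties.
\begin{enumerate}
\item[\rm(i)] For $\nu\in\Z^n$ we have $\prod_i\lambda_{c,i}(\nu)\in\Z$, and
there is $\beta_c(\nu)\in{\cal O}_K$ with
$\lambda_{c,i}(\nu)^e=\sigma_i\beta_c(\nu)$ for all $i$.
\item[\rm(ii)] A nonzero element of ${\cal O}_K$ equals $\beta_c(\nu)$ for at
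most $e$ pairs $(c,\nu)$.
\item[\rm(iii)] On $Q_c(X)$ we have $|\lambda_{c,i}|\le nX$. Each side of
$Q_c(X)$ has $\gg_nX|D_K|^{-1/2}$ elements, and
$\#Q_c(X)\gg_nX^n|D_K|^{-1/2}$.
\end{enumerate}
\end{lem}

\noindent{\bf Proof:} Fix an ideal $\ga$ in $c$ and a generator $\gamma$ of
$\ga^e$. If $e=2\ell$, take for $\gamma$ the square of a generator of
$\ga^\ell$. In both cases $N\gamma=(\pm N\ga)^e$. So there are $g_i\in\C$ with
$g_i^e=\sigma_i\gamma$ and $\prod g_i=\pm N\ga$.

Give $K\otimes\mathbb R$ the norm $\|\alpha\|=\max|\sigma_i\alpha/g_i|$. Its unit
ball has volume $\asymp N\ga$, and $\ga$ has covolume
$\asymp N\ga\,|D_K|^{1/2}$. By Minkowski's second theorem, $\ga$ has a basis
$\alpha_1,\dots,\alpha_n$ with $\prod\|\alpha_j\|\ll|D_K|^{1/2}$. A nonzero
$\alpha\in\ga$ has $\|\alpha\|^n\ge|N\alpha|/N\ga\ge1$. Hence each
$\|\alpha_j\|\ll|D_K|^{1/2}$.

For $\alpha=\sum\nu_j\alpha_j$ put $\lambda_{c,i}(\nu)=\sigma_i\alpha/g_i$ and
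$\beta_c(\nu)=\alpha^e/\gamma$. Define $Q_c(X)$ by $|\nu_j|\le X/\|\alpha_j\|$.
Then (i) and (iii) are immediate. Finally $(\beta_c(\nu))=(\alpha\ga^{-1})^e$, so
a nonzero $\beta_c(\nu)$ determines $c$, and then determines $\alpha$ up to an
$e$-th root of unity. \hfill$\Box$

\head{Notation:} Let $u_1,\dots,u_n,s$ be variables, and let $p_j$ be the $j$-th
elementary symmetric function of $u_1^e,\dots,u_n^e$. Put
$$\Delta=\prod_{i<j}(u_i^e-u_j^e),\qquad x=u_1\cdots u_n,\qquad q=s^2,\qquad
z=s\Delta.$$
Let $V$ be the closure of the image of
$\pi=(p_1,\dots,p_{n-1},x,q,z):\A^{n+1}\to\A^{n+2}$. Give each coordinate its
degree in $(u,s)$ as weight. Since $p_n=x^e$, the map $\pi$ is finite and
$\dim V=n+1$.

\begin{lem}\label{l2}
The weighted variety $V$ has exponent at most $n+1$.
\end{lem}

\noindent{\bf Proof:} Take
$\omega=z^{-1}dp_1\wedge\dots\wedge dp_{n-1}\wedge dx\wedge dq$. We have
$$dp_1\wedge\dots\wedge dp_n=\pm\Delta\,e^nx^{e-1}du_1\wedge\dots\wedge du_n,$$
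while $dp_n=ex^{e-1}dx$ and $dq/z=2\,ds/\Delta$. So $\pi^*\omega$ is a nonzero
constant times $du_1\wedge\dots\wedge du_n\wedge ds$.

Let $v$ be a valuation of $\C(u,s)$ and put $\mu=\mu(v)$. Then $v(s)\ge-\mu$.
Also $v(p_j)\ge-ej\mu$ for $1\le j\le n$, whence $v(u_i)\ge-\mu$ for all $i$. By
(b), $A_\omega(v)\ge-(n+1)\mu$. If $\mu=0$, then $v$ has a centre on $\A^{n+1}$,
and (c) applies. \hfill$\Box$

\head{Conclusion for Theorem \ref{t1}:} Let $|D_K|\le X$ and $c\in\Cl(K)[\ell]$.
Define
$$\psi_{K,c}(\nu,f)=\pi\big(\lambda_c(\nu),\,f\sqrt{d_K}\big),$$
$$Q_{K,c}=Q_c(X)\times\{f\in\Z:\ 1\le f\le X|d_K|^{-1/2}\}.$$
These are dominant polynomial maps to $V$ of bounded degree. All sides of
$Q_{K,c}$ have $\gg X^{1/2}$ elements, and
$\#Q_{K,c}\gg X^{n+1}|D_Kd_K|^{-1/2}$.

The image of $Q_{K,c}$ consists of integer points. For $p_j$, $x$ and $q$ this
follows from Lemma \ref{l1}(i). Moreover $\Delta^2$ is the discriminant of the
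characteristic polynomial of $\beta=\beta_c(\nu)$, so it is $D_K$ times the
square of an integer. Thus $z^2=f^2d_K\Delta^2$ is the square of an integer. By
homogeneity and Lemma \ref{l1}(iii), the image lies in $V[B]$ with $B\ll X$.

A point of the image with $xz\ne0$ determines the characteristic polynomial of
$\beta$. This polynomial is separable, hence irreducible. So the point
determines $K$, and leaves at most $n$ choices for $\beta\ne0$. There are then at
most $e$ choices for $(c,\nu)$, and $q$ determines $f$. For large $X$,
Proposition \ref{p3} applies with $g=xz$ and $C=ne$, and gives
$$\sum_Kh_\ell(K)\,X^{n+1}|D_Kd_K|^{-1/2}\ll X^{n+1+\eps}.$$
This proves Theorem \ref{t1}.

\medskip
For higher moments, several classes must share one discriminant. We now divide
by its square root instead of multiplying.

\head{Notation:} Let $\ell$, $r$ and $\theta$ be as in Theorem \ref{t2}. With
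variables $s$ and $u_i,u_i'$ for $1\le i\le r$, put
$$D=s^2,\qquad x_i=u_iu_i',\qquad y_i=u_i^\ell+u_i'^\ell,\qquad
z_i=(u_i^\ell-u_i'^\ell)/s,$$
so that $y_i^2-Dz_i^2=4x_i^\ell$. These functions define a generically finite
rational map $\pi_r$ from $\A^{2r+1}$ to $\A^{3r+1}$. Let $V_r$ be the closure of
its image. Give $D,x_i,y_i,z_i$ the weights $2,\ 4,\ 2\ell,\ 2\ell-1$.

\begin{lem}\label{l3}
The weighted variety $V_r$ has exponent at most $3r+2\theta+2$.
\end{lem}

\noindent{\bf Proof:} Take
$\omega=D^\theta dD\wedge\bigwedge_i(dx_i\wedge dz_i/y_i)$. Modulo $ds$ we have
$dx_i\wedge dz_i=-(\ell y_i/s)\,du_i\wedge du_i'$. So $\pi_r^*\omega$ is a nonzero
constant times
\begin{equation}\label{form}
s^{2\theta+1-r}\,ds\wedge\bigwedge_i(du_i\wedge du_i').
\end{equation}
Let $v$ be a valuation of $\C(s,u,u')$ and let $\mu=\mu(v)$. Put
$$\eta=v(s)+\mu,\qquad\rho_i=\min\{v(u_i),v(u_i')\}+2\mu,$$
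$$\tau_i=\max_{\zeta^\ell=1}v(u_i-\zeta u_i')+2\mu.$$
From $v(D)\ge-2\mu$ we get $\eta\ge0$. The functions $u_i^\ell$ and $u_i'^\ell$
are the roots of $T^2-y_iT+x_i^\ell$, where $v(y_i)\ge-2\ell\mu$ and
$v(x_i^\ell)\ge-4\ell\mu$. Hence $\tau_i\ge\rho_i\ge0$.

Any two of the $\ell$ linear forms $u_i-\zeta u_i'$ span $u_i$ and $u_i'$. So all
but at most one of them have valuation exactly $\rho_i-2\mu$. The inequality
$v(z_i)\ge-(2\ell-1)\mu$ therefore reads $\tau_i+(\ell-1)\rho_i\ge\eta$. It
follows that
$$\rho_i+\tau_i=\frac2\ell\big(\tau_i+(\ell-1)\rho_i\big)
+\Big(1-\frac2\ell\Big)(\tau_i-\rho_i)\ \ge\ \frac{2\eta}\ell.$$
In (\ref{form}) write $du_i\wedge du_i'=d(u_i-\zeta u_i')\wedge du_i'$, with
$\zeta$ attaining the maximum in $\tau_i$. By (b),
$$A_\omega(v)\ge(2\theta+2-r)(\eta-\mu)+\sum_i(\rho_i+\tau_i-4\mu)
\ge\kappa\eta-(3r+2\theta+2)\mu,$$
where $\kappa=2\theta+2-r+2r/\ell$. By the choice of $\theta$ we have
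$\kappa>0$. This proves the first half of (\ref{exp}), and the second half when
$\eta>0$. If $\mu=\eta=0$, then $v$ has a centre on the open subset $s\ne0$ of
$\A^{2r+1}$. The form (\ref{form}) is regular there, and (c) applies.
\hfill$\Box$

\head{Conclusion for Theorem \ref{t2}:} It is enough to treat the quadratic
fields with $X/2<|D_K|\le X$, for large $X$. For such a field and
${\bf c}=(c_1,\dots,c_r)\in\Cl(K)[\ell]^r$, define
$\psi_{K,\bf c}(f,\nu_1,\dots,\nu_r)$ by substituting in $\pi_r$
$$s=f\sqrt{D_K},\qquad(u_i,u_i')=f\,\lambda_{c_i}(\nu_i).$$
At integer arguments, with $\beta_i=\beta_{c_i}(\nu_i)$, this gives
$x_i\in\Z$ and
$$D=f^2D_K,\qquad y_i=f^\ell\,{\rm Tr}\,\beta_i,\qquad
z_i=f^{\ell-1}\frac{\sigma_1\beta_i-\sigma_2\beta_i}{\sqrt{D_K}}.$$
Thus $\psi_{K,\bf c}$ is a dominant polynomial map to $V_r$, of degree at most
$2\ell$, which sends integer points to integer points.

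Restrict to $f\ge1$. A point of the image with $g=x_1\cdots x_r\ne0$ determines
$K$ and $f$ through $D$, and then the nonzero elements $\beta_i$ through $y_i$
and $z_i$. By Lemma \ref{l1}(ii) it has at most $C=\ell^r$ preimages in all.

Let $L$ be the constant of Proposition \ref{p3} for these data, and take
$$Q_{K,\bf c}=\{1,\dots,L\}\times Q_{c_1}(X)\times\dots\times Q_{c_r}(X).$$
For large $X$ all its sides have at least $L$ elements, and
$\#Q_{K,\bf c}\gg X^{3r/2}$. On this box
$$D\ll X,\qquad x_i\ll X^2,\qquad y_i\ll X^\ell,\qquad z_i\ll X^{\ell-1/2},$$
the last bound because $|D_K|>X/2$. So the image lies in $V_r[B]$ with
$B\ll X^{1/2}$. Lemma \ref{l3} and Proposition \ref{p3} give
$$X^{3r/2}\sum_Kh_\ell(K)^r\ll X^{3r/2+\theta+1+\eps},$$
which proves Theorem \ref{t2}.

\head{Proof of the corollary.} For (i), apply Theorem \ref{t1} to each dyadic
range of discriminants. For (ii), keep one term in Theorem \ref{t2}. This gives
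$h_\ell(K)\ll|D_K|^{1/2-1/\ell+(1+\eps)/r}$, and we take $r$ large.

The lower bounds in (iii) are unconditional theorems of Kl\"uners \cite{kl}, and
we follow his reduction for the upper bounds. A dihedral field of degree $2\ell$
is cyclic over its quadratic subfield $K$, with conductor generated by a
positive integer $f$. Its discriminant has absolute value
$|D_K|^\ell f^{2\ell-2}$, and that of its subfields of degree $\ell$ has absolute
value $(|D_K|f^2)^{(\ell-1)/2}$ \cite[\S10.1]{cohen}. By class field theory, the
number of such fields with given $K$ and $f$ is at most
$$h_\ell(K)\cdot\#({\cal O}_K/f)^\times[\ell]\ll h_\ell(K)f^\eps.$$
By Theorem \ref{t1}, the two counts are therefore
$\ll\sum_ff^\eps(Y/f^t)^{1+\eps}$, where $(Y,t)=(X^{2/(\ell-1)},2)$ in degree
$\ell$ and $(Y,t)=(X^{1/\ell},2-2/\ell)$ in degree $2\ell$. Since $t\ge4/3$, the
sum is $O(Y^{1+\eps})$. \hfill$\Box$

\head{Remark:} The bound (\ref{moment}) for every $r$ would give
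$h_\ell(K)\ll|D_K|^\eps$, and our argument stops short of this. Consider the
monomial valuation with $v(s)=\ell$ and $v(u_i)=v(u_i')=1$. It has $\mu(v)=0$.
For the form (\ref{form}) with $\theta$ replaced by $0$, it has
$A_\omega(v)=2\ell-r(\ell-2)$. So the factor $D^\theta$ in Lemma \ref{l3} cannot
be omitted once $r\ge2\ell/(\ell-2)$.

\small
\def\refname{{\small\sc References}}
\end{document}
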